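\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\opn}{\operatorname}
\newcommand{\SK}{\opn{SK_1}}
\newcommand{\TK}{\opn{TK_1}}
\newcommand{\Nrd}{\opn{Nrd}}
\newcommand{\Spec}{\opn{Spec}}
\newcommand{\charr}{\opn{char}}
\newcommand{\im}{\opn{im}}
\newcommand{\res}{\opn{res}}
\newcommand{\cd}{\opn{cd}}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\ff}{\mathbb F}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
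\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bK}{\mathbf K}
\newcommand{\bC}{\mathbf C}

\title{The group $\mathrm{SK}_1$ of division algebras over\\ two-dimensional global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be the function field of a curve over a number field or of a surface over a finite field. We prove that
$$
\operatorname{SK}_1(D)\,=\,1
$$
for every finite-dimensional central division $F$-algebra $D$ whose degree is invertible in $F$. In characteristic $0$ there is no condition on $D$; wild ramification and real places are allowed. This proves, for all finitely generated fields, Suslin's conjecture that $\operatorname{SK}_1$ vanishes in cohomological dimension at most $3$.

With Platonov's construction, it follows that the Tannaka--Artin problem over a finitely generated field of characteristic $0$ has a positive answer exactly when the transcendence degree is at most $1$. We also deduce that for $D$ as above the torsion subgroup $\operatorname{TK}_1(D)$ of $K_1(D)$ is the finite cyclic group of roots of unity in $F$ which are reduced norms.
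\end{abstract}

\section{Introduction}

For a division ring $D$ of finite dimension over its center $F$, write $D'=[D^*,D^*]$ and let $D^{(1)}$ be the kernel of the reduced norm on $D^*$. The Tannaka--Artin problem for $F$ asks whether the reduced Whitehead group $\SK(D)=D^{(1)}/D'$ is always trivial. The answer is yes for global fields, by Wang's theorem \cite{W}. Platonov showed in \cite{P} that it is no for the field $k(x,y)$ over a global field $k$. His method, which uses valuations, led to the exact sequences of Ershov and of Hazrat and Wadsworth \cite{HW} for $\SK$ of valued and graded division algebras. Khanh, Khoa, and Wadsworth \cite{KKW} recently found the corresponding sequences for the torsion subgroup $\TK(D)$ of $K_1(D)=D^*/D'$. These sequences require a Henselian or graded center, and they contain $\SK$ of the residue algebra as an undetermined term.

One class of finitely generated fields lies between Wang's theorem and Platonov's examples. It consists of the \emph{two-dimensional global fields}, i.e., the finitely generated fields of transcendence degree $1$ over $\qq$ or $2$ over $\ff_p$. Suslin \cite{S2} conjectured that $\SK(D)=1$ when $D$ has $\ell$-power degree, $\ell\ne\charr(F)$, and the cohomological dimension $\cd_\ell(F)$ is at most $3$. For finitely generated $F$, the two-dimensional global fields are the only case of this conjecture not covered by Wang's theorem.

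The conjecture holds for algebras of prime degree by \cite{W}, for degree $4$ by theorems of Rost and Merkurjev \cite{Me}, and for $\cd_\ell(F)\le2$ by \cite{Y,S1}. Bhaskhar \cite{B} proved it for algebras of odd prime exponent $\ell\neq p$ over function fields of $p$-adic curves containing the $\ell^2$-th roots of unity. There are results for Henselian fields by Soman \cite{So} and by Hu and Tian \cite{HT}, and Matsukawa \cite{Ma} has recently treated all two-dimensional local fields. To our knowledge, the problem was open even for algebras of degree $8$ or $9$ over $\qq(x)$.

Our main result is Th.~\ref{thm:main}. It says that if $F$ is a two-dimensional global field and the degree of $D$ is invertible in $F$, then
\begin{equation}\label{eq:main}
\SK(D)\,=\,1.
\end{equation}
This includes formally real fields such as $\qq(x)$, whose $2$-cohomological dimension is infinite. We deduce in Cor.~\ref{cor:suslin} that Suslin's conjecture holds for all finitely generated fields, and that $\TK(D)\cong\mu_F\cap\Nrd(D^*)$ in the situation of \eqref{eq:main}. By Th.~\ref{thm:sharp}, the statement fails for every finitely generated field of larger dimension. We do not settle Suslin's conjecture for arbitrary fields, and we do not treat algebras of degree divisible by the characteristic.

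The proof has three parts. We first show in Th.~\ref{thm:local} that $\SK$ vanishes over the Henselization of $F$ at every valuation. The congruence theorem is not available for wild division algebras. At a divisorial valuation we replace it by Galois descent for relative $K$-theory, and at a non-discrete valuation of rank one by a calculation with symbols. Next we prove an approximation theorem, Th.~\ref{thm:approx}. It says that an element of $D^{(1)}$ can be multiplied by commutators so as to become congruent to $1$, to any given order, along a given curve on an affine model of $F$. Finally, we apply Wang's reduction to such an element. That reduction lowers the degree provided a certain solution $b$ of a Hilbert~90 equation is a reduced norm. For an element congruent to $1$ we can take $b$ congruent to $1$ as well. If the affine model is well chosen, this makes $b$ a reduced norm everywhere locally, and a Hasse principle completes the induction.

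Several ideas come from earlier work. The reduction just mentioned is that of \cite{W,Y}. Topological cyclic homology was applied to wild division algebras in \cite{HLL,Ma}. Our calculation with symbols adapts Kato's method for discrete valuations \cite{K1}, and our use of Nisnevich cohomology follows Kato and Saito \cite{KS}. The Hasse principle for reduced norms that we need, Prop.~\ref{prop:hasse}, is due in prime degree to Kato and to Merkurjev and Suslin. We reduce to that case by an induction like the one used by Parimala, Preeti, and Suresh \cite{PPS} for $p$-adic curves.

Section~2 collects notation and known results. Sections~3 and~4 treat the Henselizations of $F$. The approximation theorem is proved in Section~5 and the main theorem in Section~6. Section~7 gives the consequences.

\section{Notation and known results}\label{sec:notation}

The \emph{Kronecker dimension} of a field is its transcendence degree over the prime field, increased by $1$ in characteristic $0$. Through Section~6, $F$ is a two-dimensional global field and $\ell$ is a prime invertible in $F$. An \emph{algebra} over a field means a central simple algebra whose degree is a power of $\ell$, unless stated otherwise. For an algebra $A$ we define $A'$, $A^{(1)}$, and $\SK(A)$ as for $D$; so $K_1(A)=A^*/A'$. We say that $A$ is \emph{ramified} at an ordering of its center if it is not split by the real closure. Reduced norms are positive at such an ordering. Scalar extension of degree prime to $\ell$ is injective on $\SK$ and on the cokernel of $\Nrd$.

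A \emph{valuation} is a nontrivial Krull valuation. We write $O_w$ for the ring of a valuation $w$ on $F$, and $F_w$ for the Henselization. By Abhyankar's inequality \cite{Ab}, $w$ is of one of the following types:
\begin{enumerate}
\item[(a)] $w$ is \emph{divisorial}: it is discrete and its residue field is a global field;
\item[(b)] $w$ has rank two, and is composed of a divisorial valuation and a finite place of its residue field;
\item[(c)] $w$ has rank one and its residue field is algebraic over some $\ff_p$. Then either the value group embeds in $\qq$, or it is isomorphic to $\zz^2$ and the residue field is finite.
\end{enumerate}
A finite separable extension of $F_w$ is again the Henselization of a two-dimensional global field at a valuation of the same kind.

We use Wang's theorems that $\SK(A)=1$ if $A$ has prime index or its center is a global field. We also use the Hasse--Schilling theorem: an element of a global field is a reduced norm if it is positive at the ramified orderings. For any field $E$ of characteristic not $\ell$, put $k_i(E)=K_i^M(E)/\ell$. Then $k_i(E)\cong H^i(E,\mu_\ell^{\otimes i})$ by \cite{MS,V}. If $B$ is an $E$-algebra of degree $\ell$ and $\lambda\in E^*$, then by \cite[Th.~12.2]{MS},
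\begin{equation}\label{eq:MS}
\lambda\in\Nrd(B^*)\quad\Longleftrightarrow\quad(\lambda)\cup[B]=0\ \text{ in } H^3(E,\mu_\ell^{\otimes2}).
\end{equation}

\begin{theorem}[Kato {\cite[Th.~0.7, Th.~0.8, Prop.~5.2]{K2}}]\label{thm:kato}
An element of $H^3(F,\mu_\ell^{\otimes2})$ is zero if it vanishes over every $F_w$ and over every real closure of $F$.
\end{theorem}

For an $E$-algebra $A$ and a finite extension $L/E$ splitting $A$, let $\theta_L\colon K_2(L)\cong K_2(A_L)\to K_2(A)$ be the transfer. Suslin's reduced norm $\Nrd_2\colon K_2(A)\to K_2(E)$ commutes with scalar extension and satisfies $\Nrd_2\circ\,\theta_L=N_{L/E}$. Its composite with $\res\colon K_2(E)\to K_2(A)$ is multiplication by $\deg(A)$. The next theorem is the only result from a recent preprint on which \eqref{eq:main} depends.

\begin{theorem}[Matsukawa {\cite[Th.~5(1)]{Ma}}]\label{thm:matsukawa}
Let $E$ be a complete discretely valued field whose residue field is a nonarchimedean local field, and let $A$ be a central simple $E$-algebra. Then $\SK(A)=1$, the map $\Nrd_2$ is an isomorphism, and $K_2(E)$ is generated by norms from finite extensions splitting $A$.
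\end{theorem}

We will use Wang's reduction in the following form.

\begin{lemma}\label{lem:wang}
Let $D$ be a division algebra of degree $n>1$ over a field $E$ of characteristic not $\ell$, and let $a\in D^{(1)}$. There are a separable extension $E_1/E$ of degree prime to $\ell$ and a subfield $L\subseteq D_{E_1}$, cyclic of degree $\ell$ over $E_1$, whose centralizer $C$ contains $a$. Let $\sigma$ generate $\opn{Gal}(L/E_1)$ and put $u=\Nrd_C(a)$. Then $u$ is a product of roots of the reduced characteristic polynomial of $a$, and $N_{L/E_1}(u)=1$. If $\SK(C)=1$ and $u=b/\sigma(b)$ for some $b\in\Nrd(C^*)$, then $a\in D'$.
\end{lemma}

\begin{proof}
Take a maximal subfield $L_0$ containing $a$. Let $E_1$ be the fixed field of a Sylow $\ell$-subgroup in the Galois closure of $L_0/E$. Then $L_0E_1$ is a maximal subfield of $D_{E_1}$ and contains a field $L$ as required, and $u=N_{L_0E_1/L}(a)$. Suppose $b=\Nrd_C(c)$, and choose $z\in D_{E_1}^*$ inducing $\sigma$ on $L$. The element $a\,zcz^{-1}c^{-1}$ of $C$ has reduced norm $u\,\sigma(b)/b=1$, so it lies in $C'$. Thus $a$ is trivial in $\SK(D_{E_1})$, hence in $\SK(D)$.
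\end{proof}

Note that $C$ has degree $n/\ell$ and is Brauer equivalent to $D_L$. The next lemma is a weak congruence theorem which needs no tameness.

\begin{lemma}\label{lem:hensel}
Let $\Lambda$ be a domain and $0\ne h\in\ell\Lambda$. Let $\cA$ be a $\Lambda$-order, free as a module, such that $\cA[1/h]$ is Azumaya of $\ell$-power degree $n$. There is an integer $r\ge1$ with the following properties. Let $O\supseteq\Lambda$ be any Henselian local domain in which $h$ is a nonunit, let $E$ be its quotient field, and put $\cA_O=\cA\otimes_\Lambda O$ and $A=\cA\otimes_\Lambda E$. Then:
\begin{enumerate}[font=\normalfont]
\item[(i)] $1+h^{N+2n}O\subseteq(1+h^NO)^n$ for all $N\ge1$.
\item[(ii)] For $N>r$, every $g\in1+h^{N+r}\cA_O$ with $\Nrd(g)=1$ is trivial in $K_1(\cA_O,h^N)$, and so lies in $A'$. Hence the kernel of $K_1(\cA_O,h^{N+r})\to K_1(A)$ has trivial image in $K_1(\cA_O,h^N)$.
\end{enumerate}
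\end{lemma}

\begin{proof}
We have $(1+nz)^n=1+n^2(z+z^2q(z))$ with $q\in\zz[z]$, and $n^2$ divides $h^{2n}$. So (i) follows from Hensel's Lemma.

Let $(b_i)$ be a base of $\cA$. The linear map
$$
\Phi_1\colon\Lambda\oplus\cA^{n^2}\to\cA,\qquad(c,(u_i))\mapsto c+\textstyle\sum_i(u_ib_i-b_iu_i),
$$
is onto after inverting $h$. So $\Phi_1\Psi=h^r$ for some $r\geq1$ and some linear map $\Psi$. Put $\Phi(c,(u_i))=(1+c)\prod_i(1+u_ib_i)(1+b_iu_i)^{-1}$. For $z\in\cA_O$,
$$
\Phi(h^N\Psi(z))\,=\,1+h^{N+r}\big(z+h^{N-r}Q(z)\big),
$$
where $Q$ is a rational map whose denominators are congruent to $1$ modulo $h$. By Hensel's Lemma, $g=\Phi(c,(u_i))$ with $c\in h^NO$ and $u_i\in h^N\cA_O$. The elements $1+u_ib_i$ and $1+b_iu_i$ have the same class in $K_1(\cA_O,h^N)$. So $g$ has the class of $1+c$, and $(1+c)^n=1$. A primitive $\ell$-th root of unity in $1+h^2O$ would give $\ell\in h^2O\subseteq\ell hO$, which is impossible. Hence $c=0$. The last assertion follows, as $K_1(\cA_O,h^{N+r})$ is a quotient of $1+h^{N+r}\cA_O$.
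\end{proof}

\section{The group $\operatorname{SK}_1$ at divisorial and rank two valuations}\label{sec:discrete}

\begin{proposition}\label{prop:ranktwo}
Let $E=F_w$ with $w$ of rank two, and let $A$ be an $E$-algebra of degree $n$. Then $\SK(A)=1$, the map $\Nrd_2$ is an isomorphism, and $K_2(A)$ is generated by the groups $\theta_L(K_2(L))$ for the finite separable splitting fields $L$ of $A$. Moreover,
\begin{equation}\label{eq:nxi}
n\,\xi\,=\,\res(\Nrd_2\xi)\quad\text{for all }\xi\in K_2(A).
\end{equation}
\end{proposition}

\begin{proof}
The field $E$ is the quotient field of an excellent Henselian discrete valuation ring $O$, whose residue field $\kappa$ is the Henselization of a global field at a finite place. Let $\widehat\kappa$ be the completion of $\kappa$. Choose a complete discrete valuation ring $O_1\supseteq O$ with the same uniformizer and with residue field $\widehat\kappa$, and let $E_1$ be its quotient field. By N\'eron desingularization, $O_1$ is a direct limit of smooth $O$-algebras. Each of these has a $\widehat\kappa$-point, hence a $\kappa$-point, hence an $O$-point. So every finitely generated $E$-subalgebra of $E_1$ has an $E$-point.

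It follows that $K_i(A)\to K_i(A_{E_1})$ is injective. By Th.~\ref{thm:matsukawa}, $\SK(A)=1$ and $\Nrd_2$ is injective, which gives \eqref{eq:nxi}. Any $\omega\in K_2(E)$ becomes over $E_1$ a sum of norms from splitting fields. Spread this identity out over a finitely generated $E$-subalgebra, and specialize at an $E$-point. Then $\omega$ is a sum of norms from finite commutative $E$-algebras splitting $A$. By d\'evissage we may replace these by their residue fields. We may then replace each of these by its maximal separable subextension $L$, which still splits $A$. As $\Nrd_2\circ\,\theta_L=N_{L/E}$, the remaining assertions follow.
\end{proof}

\begin{proposition}\label{prop:divisorial}
Let $E=F_w$ with $w$ divisorial. Then $\SK(D)=1$ for every division algebra $D$ over $E$.
\end{proposition}

\begin{proof}
Let $O$ be the valuation ring of $E$ and $\kappa$ its residue field. Let $\Delta$ be the valuation ring of $D$, with maximal ideal $\fm=\varpi\Delta$. Put $\ov D=\Delta/\fm$, $Z=Z(\ov D)$, and $n=\deg(D)$. Take $a\in D^{(1)}$; so $a\in\Delta^*$.

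Suppose first that $\charr(\kappa)\ne\ell$; this case is classical. Then $D$ is tame, $Z/\kappa$ is cyclic with generator $\sigma$ induced by $\varpi$, and $N_{Z/\kappa}(\Nrd\ov a)=\ov{\Nrd(a)}=1$; see \cite{HW} and \cite[Prop.~8.49]{TW}. So $\Nrd\ov a=z/\sigma(z)$ with $z\in Z^*$. The orderings of $Z$ at which $\ov D$ is ramified are permuted by $\sigma$, and $z/\sigma(z)$ is positive at them. After multiplying $z$ by an element of $\kappa^*$, we may therefore assume that $z$ is positive at them. Then $z=\Nrd\ov u$ with $u\in\Delta^*$. The residue of $a\,\varpi u\varpi^{-1}u^{-1}$ has reduced norm $1$, so it lies in $\ov D'$. Hence $a\in(1+\fm)D'$, and the congruence theorem \cite[Th.~B.1]{HW} gives $a\in D'$.

Now suppose that $\charr(\kappa)=\ell=p$. Then $\charr(E)=0$ and $[\kappa:\kappa^p]=p$. Let $\wt E$ be the maximal unramified extension of $E$, with valuation ring $\wt O$, residue field $\wt\kappa$, and Galois group $G$. Thus $\cd_p(G)\le1$. Put
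$$
\wt D=D\otimes_E\wt E,\qquad\wt\Delta=\Delta\otimes_O\wt O,\qquad S=\wt\Delta/\varpi\wt\Delta=\ov D\otimes_\kappa\wt\kappa.
$$
The ring $S$ is a product of matrix rings over finite purely inseparable extensions of $\wt\kappa$. So $K_1(S)=(Z\otimes_\kappa\wt\kappa)^*$ has no $p$-torsion, and $K_i(S)$ is uniquely $p$-divisible for $i\ge2$ by \cite{GL}. Also $K_1(S)^G=Z^*=K_1(\ov D)$, by the theorems of Wang and Hasse--Schilling. The field $\wt E$ is a directed union of fields to which Prop.~\ref{prop:ranktwo} applies. Hence $\SK(\wt D)=1$, and $\Nrd_2\colon K_2(\wt D)\to K_2(\wt E)$ is a $G$-isomorphism. As $\wt\Delta$ is hereditary, we have the localization sequence
$$
K_2(S)\longrightarrow K_2(\wt\Delta)\longrightarrow K_2(\wt D)\overset{\partial}{\longrightarrow}K_1(S)\overset{\iota}{\longrightarrow}K_1(\wt\Delta)\longrightarrow K_1(\wt D).
$$
Let $\tau\colon K_2(\wt E)\to\wt\kappa^*$ be the tame symbol, and let $e$ be the ramification index of $D$. Then $\partial\circ\res=\tau^{\pm q}$, where $q=e\deg(\ov D)$. By \eqref{eq:nxi}, $\partial(\xi)^n=\tau(\Nrd_2\xi)^{\pm q}$. Since $n$ and $q$ are powers of $p$, the map $\Nrd_2$ identifies $\ker\partial$ with $\ker\tau$. Thus, as $G$-modules,
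\begin{equation}\label{eq:twomodules}
\ker\iota\,\cong\,\wt\kappa^*\qquad\text{and}\qquad K_2(\wt\Delta)/p\,\cong\,(\ker\tau)/p.
\end{equation}

The class of $a$ in $K_1(\wt\Delta)$ is $G$-invariant and lies in $\im\iota$. By \eqref{eq:twomodules} and Hilbert~90, it equals $\iota(z)$ for some $z\in K_1(S)^G=K_1(\ov D)$. The image of $z$ in $K_1(\Delta)$ is trivial in $K_1(D)$. So, after changing $a$ modulo $D'$, we may assume that $a$ is trivial in $K_1(\wt\Delta)$. Then $\ov a\in\ov D'$, so we may also assume that $a\in1+\fm$.

We next show that $H^1(G,T)=0$ for every quotient $G$-module $T$ of $K_2(\wt\Delta)$ which is killed by a power of $p$. As $H^1(G,-)$ is right exact on $p$-primary modules, it suffices to take $T=(\ker\tau)/p$. Since $k_2(\wt\kappa)=0$, this is the subgroup $U^1$ of $k_2(\wt E)$ generated by the symbols with one entry a principal unit. By \cite[\S\S4--5]{BK}, $U^1$ has a finite filtration whose factors are quotients of $\Omega^1_{\wt\kappa}\oplus\wt\kappa$. The quotient maps are defined using a uniformizer of $E$, so they are $G$-maps. The claim now follows from the additive Hilbert~90.

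For $s\geq1$, put $P_s=K_1(\wt\Delta/p^s,\varpi)$ and $T_s=K_2(\wt\Delta/p^s,\varpi)$. The relative $K$-groups of this nilpotent ideal are each killed by a power of $p$ \cite[Th.~A]{GH2}, and they agree with relative $p$-adic topological cyclic homology \cite{Mc}. The same holds with $\wt O$ replaced by a finite unramified extension $O_1$ of $O$. The groups $\opn{THH}_*((\Delta/p^s)\otimes_OO_1)=\opn{THH}_*(\Delta/p^s)\otimes_OO_1$ form quasi-coherent sheaves in $O_1$. Therefore $\opn{THH}$ satisfies \'etale hyperdescent in $O_1$, and so does topological cyclic homology; see \cite[\S3]{GH1} and \cite[\S5]{CM}. Since $\cd_p(G)\le1$, we obtain exact sequences, compatible as $s$ varies,
\begin{equation}\label{eq:descent}
0\longrightarrow H^1(G,T_s)\longrightarrow K_1(\Delta/p^s,\varpi)\longrightarrow P_s.
\end{equation}
Because $K_2(S)$ and $K_3(S)$ are uniquely $p$-divisible, $P_s$ injects into $K_1(\wt\Delta/p^s)$, and $T_s\cong K_2(\wt\Delta/p^s)/p^j$ for large $j$. The first fact shows that the class of $a$ lies in $H^1(G,T_s)$ for every $s$.

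Apply Lemma~\ref{lem:hensel}(ii) to $\Delta$ with $h=p$, and take $s>r$. It shows that the image of $K_2(\wt\Delta/p^{s+r})$ in $K_2(\wt\Delta/p^s)$ comes from $K_2(\wt\Delta)$. So $T_{s+r}\to T_s$ factors through a module $T$ as above, and it induces zero on $H^1(G,-)$. By \eqref{eq:descent}, $a$ is trivial in $K_1(\Delta/p^s)$. Hence $a\in(1+p^s\Delta)D'$ for all large $s$, and Lemma~\ref{lem:hensel}(ii) gives $a\in D'$.
\end{proof}

\section{The group $\operatorname{SK}_1$ at the remaining valuations}\label{sec:rankone}

In this section $E=F_w$ with $w$ of type (c). Let $\Gamma$ be the value group and $p$ the residue characteristic.

\begin{lemma}\label{lem:symbols}
Suppose that $F$ contains a primitive $\ell$-th root of unity.
\begin{enumerate}[font=\normalfont]
\item[(i)] If $\Gamma$ embeds in $\qq$, then $k_3(E)=0$.
\item[(ii)] If $\Gamma\cong\zz^2$, then $k_3(E)$ has order $\ell$. Every nonzero $\beta\in k_2(E)$ is a symbol, and $\beta\cdot\{\lambda\}\ne0$ for some $\lambda\in E^*$.
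\end{enumerate}
\end{lemma}

\begin{proof}
Call $f\in E^*$ \emph{unramified} if $E(f^{1/\ell})/E$ is unramified. Modulo $\ell$-th powers these elements form a group of order at most $\ell$, with equality if $\Gamma\cong\zz^2$. Let $f_0$ generate it. All units are norms from $E(f_0^{1/\ell})$. So $\{f_0,s\}$ depends only on $w(s)\in\Gamma/\ell\Gamma$, and $\{f_0,s,t\}$ depends only on $w(s)\wedge w(t)\in\bigwedge^2(\Gamma/\ell\Gamma)$. Call $s,t$ \emph{independent} if this exterior product is nonzero. In that case $\{f_0,s,t\}\ne0$ by \eqref{eq:MS}, since the reduced norms of the symbol algebra $(f_0,s)$ have values in $\zz w(s)+\ell\Gamma$. If $\ell=p$, put $\epsilon=p\,w(p)/(p-1)$. Then $1+z$ is unramified if $w(z)\ge\epsilon$ and is a $p$-th power if $w(z)>\epsilon$; and we may take $w(f_0-1)\ge\epsilon$.

We will prove that $k_3(E)$ is generated by the symbols $\{f_0,s,t\}$. For $\Gamma\cong\zz^2$, we will also prove that a nonzero $\beta\in k_2(E)$ has one of the following forms:
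\begin{enumerate}
\item[(1)] $\{s,t\}$, with $s,t$ independent;
\item[(2)] $\{f_0,s\}$, with $w(s)\notin\ell\Gamma$;
\item[(3)] $\{1-u,s\}$, with $\ell=p$, $\,0<w(u)<\epsilon$, and $u,s$ independent.
\end{enumerate}
This suffices. In case (1) take $\lambda=f_0$, and in case (2) take $\lambda$ independent of $s$. For case (3), apply the Steinberg relation to $(1-u)/(1-uz)$ to get
\begin{equation}\label{eq:steinberg}
\{1-u,\,1-z\}\,=\,\{1-uz,\,-u(1-z)/(1-u)\}.
\end{equation}
With $z=(1-f_0)/u$ this reads $\{1-u,1-z\}=\{f_0,u\}$. So we can take $\lambda=1-z$.

If $\ell\ne p$, all units are unramified, and the assertion about $k_3(E)$ is clear. If also $\Gamma=\zz w(x)\oplus\zz w(y)$, then $\beta=j\{x,y\}+\{f_0,s\}$. This has form (2) if $\ell\mid j$. Otherwise it equals $\{x^jf_0^b,yf_0^c\}$ for suitable $b,c$. So assume that $\ell=p$.

Blow up the center of $w$ repeatedly, starting from a regular projective model of $F$. This gives a chain of two-dimensional regular local rings $(R,\fm)$ with finite residue fields, whose union is $O_w$ \cite{Ab}. Given regular parameters $x,y$ of $R$, a \emph{monomial} is a unit of $R$ times $x^iy^j$, and $(i,j)\in\zz^2$ is its \emph{exponent}. By embedded resolution of curves, any finitely many elements of $F^*$ are monomials for $R$ far enough along the chain. As $F$ is dense in $E$, we may assume that the given element of $k_2(E)$ or $k_3(E)$ is a sum of symbols of monomials. We may also assume that $p$ is a monomial, and that $w(x),w(y)$ form a base of $\Gamma$ if $\Gamma\cong\zz^2$.

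For an ideal $I\subseteq\fm$ generated by monomials, let $W_i(I)\subseteq k_i(E)$ be generated by the symbols of monomials with first entry in $1+I$. Since $1+\fm^j\subseteq E^{*p}$ for large $j$, we have $W_i(\fm^j)=0$ for large $j$. Each element of $I$ is a sum of monomials in $I$. So modulo $E^{*p}$, each element of $1+I$ is a product of factors $1-m$ with $m\in I$ a monomial. Also $R^*=R^{*p}(1+\fm)$. Thus \eqref{eq:steinberg} gives
\begin{equation}\label{eq:deeper}
\{1+I,\,R^*\}\,\subseteq\,W_2(I\fm).
\end{equation}
If the exponents of the monomials $s,t$ form a base of $(\zz/p)^2$, then repeated use of \eqref{eq:deeper} gives
\begin{equation}\label{eq:normalform}
W_2(I)\,=\,\{1+I,\,s\}+\{1+I,\,t\}.
\end{equation}

For real $\gamma>0$ (we view $\Gamma\subseteq\mathbb R$), let $I_\gamma$ and $I_{>\gamma}$ be generated by the monomials in $R$ of value $\ge\gamma$ and $>\gamma$, respectively. These monomials have only finitely many values $\le\epsilon$. Let $m\in\fm$ be a monomial of value $\gamma<\epsilon$ whose exponent is divisible by $p$. Write $m\in m_1^p(1+\fm)$ with $m_1$ a monomial. Then $(1-m)(1-m_1)^{-p}\in1+m\fm+pm_1R$, and $w(pm_1)>\gamma$. So, for such $m$,
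\begin{equation}\label{eq:ppower}
1-m\,\in\,(1+I_{>\gamma})\,E^{*p}.
\end{equation}

Every symbol of three monomials lies in $W_3(\fm)$. Let $m\in\fm$ be any monomial of value $\gamma<\epsilon$. By \eqref{eq:deeper}, the class of $\{1-m,s,t\}$ modulo $W_3(I_{>\gamma})$ is an alternating bilinear function of the exponents of $s,t$ in $(\zz/p)^2$. It is zero by \eqref{eq:ppower} if the exponent of $m$ is divisible by $p$. Otherwise it is zero because it vanishes for $s=m$. Hence $W_3(\fm)=W_3(I_\epsilon)$, which proves the assertion about $k_3(E)$.

Now let $\Gamma\cong\zz^2$. We have $\beta\in j\{x,y\}+W_2(\fm)$ for some $j$. If $p\nmid j$, then $\beta\in\{s,t\}+W_2(\fm^i)$ with $s,t$ independent monomials and $i=1$. By \eqref{eq:normalform}, $\beta=\{s,t\}+\{f,t\}+\{s,g\}$ with $f,g\in1+\fm^i$. By \eqref{eq:deeper}, $\beta\in\{sf,tg\}+W_2(\fm^{i+1})$. Iterating, we reach form (1).

If $p\mid j$, take the largest $\gamma\le\epsilon$ with $\beta\in W_2(I_\gamma)$. If $\gamma=\epsilon$, then $\beta$ has form (2). Let $\gamma<\epsilon$. The monomials of value $\gamma$ all have the same exponent. By \eqref{eq:ppower} and the maximality of $\gamma$, it is not divisible by $p$. By \eqref{eq:normalform}, \eqref{eq:deeper}, and the relation $\{1-u,u\}=0$, we get $\beta\in\{1-u,s\}+W_2(I_{>\gamma})$, where $u,s$ are independent monomials and $w(u)=\gamma$. Pass to a later ring $R$ in the chain, whose maximal ideal $\fm$ contains $u^{-1}I_{>\gamma}$. Then $\beta\in\{1-u,s\}+W_2(u\fm^i)$ with $i=1$. By \eqref{eq:normalform},
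$$
\beta\,=\,\{1-u,s\}+\{f,s\}+\{1-uz,u\}\qquad\text{with } f\in1+u\fm^i,\ z\in\fm^i.
$$
By \eqref{eq:steinberg} and \eqref{eq:deeper}, $\beta\in\{(1-u)f,\,s(1-z)\}+W_2(u\fm^{i+1})$. Here $1-(1-u)f$ is $u$ times a unit. Iterating, we reach form (3).
\end{proof}

\begin{theorem}\label{thm:local}
For every valuation $w$ on $F$ and every algebra $A$ over $F_w$, we have $\SK(A)=1$.
\end{theorem}

\begin{proof}
By Section~\ref{sec:discrete}, we may assume that $w$ is of type (c). We may also assume that $\mu_\ell\subseteq F$ and that $A=D$ is a division algebra. We use induction on $n=\deg(D)$, for all such fields at once. Take $a\in D^{(1)}$ and apply Lemma~\ref{lem:wang}. We may replace $E$ by $E_1$. Write $u=b/\sigma(b)$ with $b\in L^*$. It suffices to show that $b\in E^*\Nrd(C^*)$.

If $\Gamma$ embeds in $\qq$, then $\cd_\ell(L)\le2$, by Lemma~\ref{lem:symbols}(i) applied to the finite separable extensions of $L$. So $\Nrd(C^*)=L^*$ by \cite[\S24]{S1}.

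Let $\Gamma\cong\zz^2$. For $M/E$ finite separable, put $H(M)=H^3(M,\qq_\ell/\zz_\ell(2))$. Its $\ell$-torsion subgroup is $k_3(M)$, of order $\ell$. As $E$ is not formally real, $\cd_\ell(E)\le3$; so corestriction between two such fields is onto on $k_3$. Hence it is injective on $H$. Let $B$ be an $M$-algebra of exponent $m>1$, and put $\Theta(B)=\{(\lambda)\cup[B]\mid\lambda\in M^*\}\subseteq H(M)$. By Lemma~\ref{lem:symbols}(ii), $(m/\ell)[B]$ is the class of an algebra $B_0$ of degree $\ell$, and $\Theta(B)$ is cyclic of order $m$. By induction on $m$, the index of $B$ is $m$.

Moreover, $(\lambda)\cup[B]=0$ implies $\lambda\in\Nrd(B^*)$. For, by \eqref{eq:MS}, $\lambda=N_{M_1/M}(\lambda_1)$ for a maximal subfield $M_1$ of $B_0$. Then $(\lambda_1)\cup[B_{M_1}]=0$ since corestriction is injective, and induction on $m$ applies.

In particular, $|\Theta(D)|=n$ and $|\Theta(C)|=n/\ell$. The restriction $\Theta(D)\to\Theta(C)$ is onto, since its composite with corestriction is multiplication by $\ell$. So $(\lambda b)\cup[C]=0$ for some $\lambda\in E^*$, and then $\lambda b\in\Nrd(C^*)$.
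\end{proof}

\section{An approximation theorem for $K_1$}\label{sec:approx}

Let $A$ be an $F$-algebra of degree $n$, and let $\Lambda_0$ be a normal finitely generated ring with quotient field $F$. Choose a $\Lambda_0$-order $\cA_0\subseteq A$ which is free as a module. Choose a nonzero nonunit $h\in\ell\Lambda_0$ such that $\cA_0[1/h]$ is Azumaya. Put
\begin{equation}\label{eq:setup}
\Lambda\,=\,(1+h\Lambda_0)^{-1}\Lambda_0\qquad\text{and}\qquad\cA\,=\,\cA_0\otimes_{\Lambda_0}\Lambda.
\end{equation}
Every maximal ideal of $\Lambda$ contains $h$, has height $2$, and has finite residue field. In particular, $1+h^N\cA$ is a subgroup of $A^*$.

\begin{theorem}\label{thm:approx}
Let $N\ge1$.
\begin{enumerate}[font=\normalfont]
\item[(i)] $A^{(1)}\subseteq(1+h^N\cA)\,A'$.
\item[(ii)] If $n=\ell$, there is an $M$ such that every $a\in A^*$ with $\Nrd(a)\in1+h^M\Lambda$ lies in $(1+h^N\cA)\,A'$.
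\item[(iii)] If $\lambda\in F^*$ is a reduced norm of $A$ over every $F_w$, then $\lambda\in(1+h^N\Lambda)\Nrd(A^*)$.
\end{enumerate}
\end{theorem}

We need three lemmas for the proof. A \emph{model} is a regular integral scheme $X$, projective and birational over $\Spec\Lambda$. Models are cofinal among the projective birational $\Lambda$-schemes \cite{Li}. Let $Z\subseteq X$ be the zero set of $h$. It contains all closed points, and $X\setminus Z=\Spec\Lambda[1/h]$. For $y\in X$, let $O_y$ be the Henselization of the local ring and $F_y$ its quotient field, and put $\cA_y=\cA\otimes_\Lambda O_y$.

We write $x$ for closed points and $\eta$ for points of codimension one. A \emph{branch} at $x$ is a height one prime $\fp$ of $O_x$. Let $O_\fp$ be the Henselization of $(O_x)_\fp$, and define $F_\fp$ and $\cA_\fp$ as before. The branches lying over $\eta$ correspond to the places of the global field $\kappa(\eta)$ centered on $X$. The residue field $\kappa(\fp)$ is the Henselization of $\kappa(\eta)$ at that place, and $F_\fp$ is the Henselization of $F$ at the resulting rank two valuation.

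\begin{lemma}\label{lem:model}
Let $a\in A^{(1)}$. There is a model $X$ such that $a$ is trivial in $K_1(A_{F_y})$ for every non-generic $y\in X$. Likewise, for $\lambda$ as in Th.~\ref{thm:approx}(iii), there is a model such that $\lambda$ is a reduced norm over every such $F_y$.
\end{lemma}

\begin{proof}
In both cases the required property holds over every $F_w$, by Th.~\ref{thm:local} or by hypothesis. This settles the points outside $Z$. Let $\mathcal V$ be the set of valuations with $\Lambda\subseteq O_w$ and $w(h)>0$, and take $w\in\mathcal V$. The field $F_w$ is the direct limit of the fields $F_y$, where $y$ is the center of $w$ on a varying model. So for some model $X_w$ the property holds over the function field of a connected \'etale $X_w$-scheme $U$ which has a section over a locally closed subset $Y_w$ containing the center of $w$. If $X$ dominates $X_w$ and $y\in X$ maps into $Y_w$, then $U$ has an $O_y$-point; so the property holds over $F_y$.

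The valuations centered in $Y_w$ form an open set for the constructible topology, in which $\mathcal V$ is compact. So finitely many of these sets cover $\mathcal V$. Take $X$ dominating the corresponding $X_w$. Every point of $Z$ is the center of a valuation in $\mathcal V$, so $X$ is as required.
\end{proof}

For a $\Lambda$-scheme $U$, let $\bK(U)$ be the nonconnective $K$-theory spectrum of perfect complexes of $\cA\otimes_\Lambda\mathcal O_U$-modules. Put
$$
\bK_N(U)=\opn{fib}\big(\bK(U)\to\bK(U\otimes_\Lambda\Lambda/h^N)\big),\qquad
\bC_N(U)=\opn{cofib}\big(\bK_N(U)\to\bK(U\otimes_\Lambda F)\big).
$$
Since $h$ lies in the radical of $\cA$, we have $K_0(\cA,h^N)=0$, and $K_1(\cA,h^N)$ is a quotient of $1+h^N\cA$. Therefore,
\begin{equation}\label{eq:pi1}
\pi_1\bC_N(\Spec\Lambda)\,=\,A^*\big/(1+h^N\cA)A'.
\end{equation}
Pro-groups below are indexed by $N$. The next lemma is pro-descent for blow-ups \cite{KST}, \cite[Th.~A.8]{LT}, with coefficients in $\cA$. We recall why it holds with these coefficients.

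\begin{lemma}\label{lem:prodescent}
For every model $X$ and every $i$, the map $\{\pi_i\bC_N(\Spec\Lambda)\}\to\{\pi_i\bC_N(X)\}$ is an isomorphism of pro-groups.
\end{lemma}

\begin{proof}
It suffices to prove this for $\bK_N$. As $\Lambda$ is normal of dimension two, $X$ is the blow-up of an ideal $I$ with $\Lambda/I$ Artinian. Some power of $I$ has a reduction $J$ with the same radical which is locally generated by two elements. These form a regular sequence, as $\Lambda$ is Cohen--Macaulay. The blow-up $X_1$ of $J$ receives a finite map from $X$, which is an isomorphism where $h$ is invertible. Since $h$ is a central non-zero-divisor, pro-excision \cite[\S2.4]{LT} applies on each affine open subset of $X_1$. By Zariski descent, $\{\pi_i\bK_N(X_1)\}\cong\{\pi_i\bK_N(X)\}$.

Thomason's semiorthogonal decomposition \cite{T} of the perfect complexes on $X_1$ is $\Lambda$-linear. So it can be tensored with $\cA$ and with $\cA/h^N$. It shows that $\bK_N(X_1)$ is the sum of $\bK_N(\Spec\Lambda)$ and the fiber of
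$$
K(\cA/J)\,\longrightarrow\,K\big(\cA/J\otimes^{\mathbf L}_\Lambda\Lambda/h^N\big).
$$
As $h$ is nilpotent in $\Lambda/J$, the underlying map of pro-rings is an isomorphism on pro-homotopy groups. Hence so is the map on $K$-theory, by \cite[\S2.4]{LT}.
\end{proof}

Now fix a model $X$. All sheaves and cohomology groups are for its small Nisnevich site. Let $\cF$ be an abelian sheaf which vanishes over the generic point. On the punctured spectrum of $O_x$ it is a direct sum of sheaves supported at closed points, so it has no higher cohomology there. The coniveau spectral sequence therefore gives $H^i(X,\cF)=0$ for $i\ge2$, and an exact sequence (cf.~\cite[\S1]{KS})
\begin{equation}\label{eq:coniveau}
H^0(X,\cF)\to\bigoplus_\eta\cF(O_\eta)\to\bigoplus_x\opn{coker}\Big(\cF(O_x)\to\bigoplus_{\fp\subset O_x}\cF(O_\fp)\Big)\to H^1(X,\cF)\to0.
\end{equation}
The presheaf $\bC_N$ satisfies Nisnevich descent \cite{TT,CM} and vanishes over the generic point. Let $\cG_N$ and $\cF_N$ be the sheaves associated to $\pi_1\bC_N$ and $\pi_2\bC_N$. The descent spectral sequence reduces to
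\begin{equation}\label{eq:nis}
0\longrightarrow H^1(X,\cF_N)\longrightarrow\pi_1\bC_N(X)\longrightarrow H^0(X,\cG_N)\longrightarrow0.
\end{equation}
For $y\in Z$, the group $\cG_N(O_y)$ is $K_1(A_{F_y})$ modulo the image of $1+h^N\cA_y$. For $\eta\notin Z$, the localization sequence gives $\cF_N(O_\eta)=K_1(\cA\otimes\kappa(\eta))$. It also shows that $\cG_N(O_\eta)$ is $K_1(A_{F_\eta})$ modulo the classes whose reduced norm is a unit. The same descriptions hold at branches.

\begin{lemma}\label{lem:H1}
With $r$ as in Lemma~\ref{lem:hensel} and $N>r$, the map $H^1(X,\cF_{N+r})\to H^1(X,\cF_N)$ is zero.
\end{lemma}

\begin{proof}
At a point $y$ over $Z$ there is an exact sequence
$$
K_2(\cA_y,h^N)\to K_2(A_{F_y})\to\cF_N(O_y)\to K_1(\cA_y,h^N)\to K_1(A_{F_y}).
$$
Let $\cF\subseteq\cF_N$ be the subsheaf of sections with trivial image in $K_1(\cA_y,h^N)$ at all points over $Z$. By Lemma~\ref{lem:hensel}(ii), $\cF_{N+r}$ maps into $\cF$. So it suffices to prove that $H^1(X,\cF)=0$, which we do by means of \eqref{eq:coniveau}.

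We first claim that for each closed point $x$ the map
\begin{equation}\label{eq:K2approx}
K_2(A_{F_x})\,\longrightarrow\,\bigoplus_{\fp\ni h}\cF(O_\fp)\,=\,\bigoplus_{\fp\ni h}K_2(A_{F_\fp})\big/\im K_2(\cA_\fp,h^N)
\end{equation}
is onto. Let $Q$ be its cokernel. For large $M$, the symbols $\{1+\fp^MO_\fp,F_\fp^*\}$ come from $K_2(O_\fp,h^N)$. This is clear if the second entry is a unit. For a uniformizer $\pi$, the symbol $\{1-z\pi,\pi\}$ is the Dennis--Stein symbol $\langle z,\pi\rangle$, which is trivial modulo $z$. So by weak approximation in $F_x$, each group $K_2(F_\fp)$ has trivial image in $Q$. By \eqref{eq:nxi}, $nQ=0$.

By Prop.~\ref{prop:ranktwo}, $Q$ is generated by elements $\theta_{L_1}\{s,t\}$, with $L_1$ a finite separable splitting field of some $A_{F_\fp}$. The field $L_1$ is a direct factor of a maximal \'etale subalgebra of a matrix algebra over $A_{F_\fp}$. Approximate a generator of this subalgebra by a matrix over $A_{F_x}$. By Krasner's Lemma, we get an \'etale $F_x$-algebra $L$ splitting $A$, such that $L_1$ is a factor of $L\otimes F_\fp$. Now $L^*$ is dense in $\prod_{\mathfrak q\ni h}(L\otimes F_{\mathfrak q})^*$, where the $n$-th powers are open. Choose $s_1,t_1\in L^*$ which modulo $n$-th powers equal $s,t$ in $L_1$ and equal $1$ in all other factors. The image of $\theta_L\{s_1,t_1\}$ under \eqref{eq:K2approx} is then congruent to $\theta_{L_1}\{s,t\}$ modulo $n$. Hence $Q=nQ=0$, proving the claim.

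Thus $H^1(X,\cF)$ is generated by the images of the groups $\cF(O_\fp)=K_1(\cA\otimes\kappa(\fp))$ with $h\notin\fp$. Take such a branch $\fp$ at $x$. Let $V_\fp$ be the image of $1+h^N\cA_x$ in $(\cA\otimes\kappa(\fp))^*$. It is open for the valuation topology of $\kappa(\fp)$, since $O_x/\fp$ has finite normalization. We claim that $V_\fp$ has trivial image in $H^1(X,\cF)$. As $O_x$ is regular, $\fp$ has a generator $f$. For $g\in1+h^N\cA_x$, consider the product $\{g,f\}\in K_2(A_{F_x})$. At a branch $\mathfrak q\ni h$ it comes from $K_2(\cA_{\mathfrak q},h^N)$, because $f$ is a unit there. At any other branch $\mathfrak q\ne\fp$ it comes from $K_2(\cA_{\mathfrak q})$. Its image in $\cF(O_\fp)$ is the class of $g^{\pm1}$. This proves the claim.

Finally, let $\fp$ lie over $\eta\notin Z$, and let $u\in(\cA\otimes\kappa(\fp))^*$. The closed points in the closure of $\eta$ lie in $Z$, so only finitely many branches lie over $\eta$. By weak approximation, some element of $(\cA\otimes\kappa(\eta))^*$ lies in $uV_\fp$, and in $V_{\mathfrak q}$ for every other branch $\mathfrak q$ over $\eta$. By \eqref{eq:coniveau}, $u$ has trivial image in $H^1(X,\cF)$.
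\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
By \eqref{eq:pi1}, \eqref{eq:nis}, and Lemmas~\ref{lem:prodescent} and~\ref{lem:H1}, for every model $X$ we have an isomorphism of pro-groups
\begin{equation}\label{eq:proiso}
\big\{A^*\big/(1+h^N\cA)A'\big\}\ \overset{\sim}{\longrightarrow}\ \big\{H^0(X,\cG_N)\big\}.
\end{equation}

For (i), let $a\in A^{(1)}$ and take $X$ as in Lemma~\ref{lem:model}. Then $a$ has trivial image in every $H^0(X,\cG_M)$. So (i) follows from \eqref{eq:proiso}.

For (ii), fix any model. By \eqref{eq:proiso} there is an $M_1$ such that every $a\in A^*$ with trivial image in $H^0(X,\cG_{M_1})$ lies in $(1+h^N\cA)A'$. Put $M=M_1+2n$, and suppose $\Nrd(a)\in1+h^M\Lambda$. For $y\in Z$, Lemma~\ref{lem:hensel}(i) gives $\Nrd(a)=c^n$ with $c\in1+h^{M_1}O_y$. As $n$ is prime, $a$ and $c$ have the same class in $K_1(A_{F_y})$. Outside $Z$, the element $\Nrd(a)$ is a unit. So $a$ has trivial image in $H^0(X,\cG_{M_1})$.

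For (iii), take $X$ as in Lemma~\ref{lem:model}. For each non-generic $y$ choose $a_y\in A_{F_y}^*$ of reduced norm $\lambda$. For any $M$, the class of $a_\eta$ in $\cG_M(O_\eta)$ is trivial for almost all $\eta$. If $\fp$ is a branch at $x$ over $\eta$, then $a_x$ and $a_\eta$ agree in $K_1(A_{F_\fp})$, by Prop.~\ref{prop:ranktwo}. By \eqref{eq:coniveau}, the family $(a_\eta)$ comes from $H^0(X,\cG_M)$. Take $M$ large. By \eqref{eq:proiso}, there is an $a\in A^*$ which agrees with $a_\eta$ in $\cG_N(O_\eta)$ for all $\eta$. Then $h^{-N}(\lambda/\Nrd(a)-1)$ is regular at every $\eta$. So it lies in $H^0(X,\mathcal O_X)=\Lambda$.
\end{proof}

\section{Triviality of $\operatorname{SK}_1$ over two-dimensional global fields}\label{sec:main}

We first choose $\Lambda_0$ so that the valuations not centered on it impose no conditions.

\begin{lemma}\label{lem:affine}
Given finitely many $F$-algebras, there is a normal finitely generated ring $\Lambda_0$ with quotient field $F$, such that all these algebras are split by $F_w$ whenever $\Lambda_0\not\subseteq O_w$.
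\end{lemma}

\begin{proof}
If $\charr(F)=0$, put $k=\qq$ and $O=\zz$. Otherwise take a subfield $k=\ff_p(s)$ with $s$ transcendental. By Tsen's theorem, and as $\ell\ne p$, the algebras are split by $Fk_1$ for some finite Galois extension $k_1/k$. Choose a place $v_0$ of $k$ which splits completely in $k_1$, and let $O$ be the ring of elements of $k$ regular outside $v_0$. If $O\not\subseteq O_w$, then $w$ extends $v_0$, so $k_1\subseteq F_w$. Thus, in either characteristic, we need only consider valuations with $O\subseteq O_w$.

Assume the algebras are not all split, and let $f\in F[T]$ be the minimal polynomial of a generator of a common separable splitting field. There is a place $P$ of the function field $F/k$ such that $f$ has a root in $F_P$. To see this, scale $f$ so that its coefficients have poles at only one place. Let $d$ be its discriminant. For $z$ with a pole of large order at that place and no other poles, take for $P$ any zero of $f(f(0)dz)/f(0)$.

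Choose $\rho\in F$ very close to the root in $F_P$, and put $\delta=f(\rho)/f'(\rho)$. Then
$$
f(\rho+\delta T)/f(\rho)\,=\,1+T+\textstyle\sum_{i\ge2}z_iT^i,
$$
where all $z_i$ vanish at $P$. By Hensel's Lemma, $f$ has a root in $F_w$ whenever all $w(z_i)>0$.

Choose $t\in F$ whose only pole is $P$. The non-leading coefficients of the characteristic polynomials of the $z_i$ over $k(t)$ vanish at $t=\infty$. After multiplying $t$ by a suitable nonzero element of $O$, each of these coefficients has the form $g/(1+g_1)$ with $g,g_1\in t^{-1}O[t^{-1}]$. So if $O\subseteq O_w$ and $w(t)<0$, then all $w(z_i)>0$. Take for $\Lambda_0$ the integral closure of $O[t]$ in $F$.
\end{proof}

From now on we form \eqref{eq:setup} with such a ring $\Lambda_0$, and with one $h$ for all the algebras involved. Let $\ov\Lambda$ be the integral closure of $\Lambda$ in an algebraic closure of $F$. Then $1+h^N\ov\Lambda$ is a group for each $N\ge1$.

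\begin{lemma}\label{lem:localnorm}
Let $A$ be one of these algebras, of degree $n$, and let $L/F$ be finite. Suppose that $b\in L\cap(1+h^{2n+1}\ov\Lambda)$ is positive at every ordering at which $A_L$ is ramified. Then $b$ is a reduced norm of $A$ over $L_w$ for every valuation $w$ on $L$.
\end{lemma}

\begin{proof}
If $\Lambda_0\not\subseteq O_w$, then $L_w$ splits $A$. Otherwise let $\fp\ne0$ be the center of $w$ on $\Lambda_0$. If $h\in\fp$, then $b\in1+h^{2n+1}O_w$, so $b$ is an $n$-th power in $L_w$. If $h\notin\fp$ and $\fp$ is maximal, then $L_w$ splits $A$, as $\Lambda_0/\fp$ is finite.

In the remaining case $\fp$ has height one and $h\notin\fp$. Then $w$ is divisorial, and $A$ has a central simple reduction $\ov A$ over the residue field $\kappa$. Let $\pi$ be a uniformizer, and write $b=\pi^jb_0$ with $b_0$ a unit. An ordering of $\kappa$ at which $\ov A$ is ramified lifts to two orderings of $L_w$, giving $\pi$ opposite signs, and $A$ is ramified at both. So if there is such an ordering, then $j$ is even and $\ov{b_0}$ is positive at it. By the Hasse--Schilling theorem and Hensel's Lemma, $b_0$ is a reduced norm over $L_w$.

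If $\fp+h\Lambda_0\ne\Lambda_0$, then $\Lambda\subseteq O_w$; so $j=0$, and we are done. Otherwise, compose $w$ with any finite place of $\kappa$. The resulting valuation either has no center on $\Lambda_0$, or is centered at a maximal ideal not containing $h$. So its Henselization splits $A$. Thus $\ov A$ is split at all finite places. Hence either $\ov A$ is split, or it has index $2$ and $j$ is even. In both cases $\pi^j$ is a reduced norm.
\end{proof}

\begin{proposition}\label{prop:hasse}
Let $A$ be an $F$-algebra and let $\lambda\in F^*$. Suppose that $\lambda$ is a reduced norm over every $F_w$, and is positive at every ordering at which $A$ is ramified. Then $\lambda\in\Nrd(A^*)$.
\end{proposition}

\begin{proof}
We may assume that $\mu_\ell\subseteq F$. Put $n=\deg(A)$ and $N=2n+1$. We use repeatedly that $N_{L/F}(\Nrd(A_L^*))\subseteq\Nrd(A^*)$, and that the hypotheses are unchanged when $\lambda$ is multiplied by a reduced norm.

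We first reduce to the case where $A$ is ramified at no ordering. If there is such an ordering, then $\ell=2$ and $-\lambda$ is not a square. By Th.~\ref{thm:approx}(iii), we may assume that $\lambda\in1+h^{N+1}\Lambda$. Put
$$
L=F(\sqrt{-\lambda}\,)\qquad\text{and}\qquad b=\frac{2\lambda+(1-\lambda)\sqrt{-\lambda}}{1+\lambda}.
$$
Then $N_{L/F}(b)=\lambda$. Also $b-1=(\lambda-1)(1-\sqrt{-\lambda}\,)/(1+\lambda)\in h^N\ov\Lambda$, since $1+\lambda\in2\Lambda^*$. The element $\lambda$ is negative at every ordering of $L$, so $A_L$ is ramified at none. By Lemma~\ref{lem:localnorm}, the pair $(A_L,b)$ satisfies the hypotheses, and it suffices to treat this pair.

So assume that $A$ is ramified at no ordering, and has exponent $m>1$. The class $\beta=(m/\ell)[A]$ is a sum of classes of symbol algebras of degree $\ell$ which are ramified at no ordering. This follows from \cite{MS} if $F$ has no orderings. Otherwise $\ell=2$, and $\beta\cup(-1)^i=0$ for some $i$ by \cite{Ar}. Then by \cite[Th.~3.3]{OVV}, $\beta$ is a sum of classes $(s)\cup(t)$ with $(s)\cup(-1)^i=0$, and each such $s$ is totally positive. Let $j$ be the least number of terms in such a sum. We argue by induction on $(m,j)$, ordered lexicographically, for all two-dimensional global fields at once.

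Let $B$ be the first symbol algebra in a shortest sum; it is a division algebra. Choose $\Lambda_0$ and $h$ for $A$ and $B$ together, and let $\mathcal B$ be the order in $B$. Take $M\ge N$ as in Th.~\ref{thm:approx}(ii) for $B$. By Th.~\ref{thm:approx}(iii) for $A$, we may assume that $\lambda\in1+h^M\Lambda$. By Lemma~\ref{lem:localnorm}, $\lambda$ is then a reduced norm of $B$ over every $F_w$. By Th.~\ref{thm:kato} and \eqref{eq:MS}, $\lambda=\Nrd_B(b)$ for some $b\in B^*$. By the choice of $M$, we may take $b\in1+h^N\mathcal B$.

Let $L$ be a maximal subfield of $B$ containing $b$. Then $b\in1+h^N\ov\Lambda$ and $N_{L/F}(b)=\lambda$. By Lemma~\ref{lem:localnorm}, the pair $(A_L,b)$ satisfies the hypotheses. As $L$ splits $B$, the invariant $(m,j)$ is smaller for $A_L$. So $b\in\Nrd(A_L^*)$ by induction, and $\lambda\in\Nrd(A^*)$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $F$ be a two-dimensional global field, and let $D$ be a central simple $F$-algebra of any degree invertible in $F$. Then
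$$
\SK(D)\,=\,1.
$$
\end{theorem}

\begin{proof}
By Morita invariance and primary decomposition, we may assume that $D$ is a division algebra of $\ell$-power degree $n>1$. We use induction on $n$, for all $F$ at once. Form \eqref{eq:setup} for $D$, with $\Lambda_0$ as in Lemma~\ref{lem:affine}. Take $a\in D^{(1)}$. By Th.~\ref{thm:approx}(i), we may assume that $a\in1+h^{2n+2}\cA$. Then the roots of the reduced characteristic polynomial of $a$ lie in $1+h^{2n+2}\ov\Lambda$.

Let $L$, $\sigma$, $C$, and $u$ be as in Lemma~\ref{lem:wang}. Then $u$ and its conjugates lie in $1+h^{2n+2}\ov\Lambda$. Put
$$
b\,=\,\tfrac1\ell\,\big(1+u+u\,\sigma(u)+\cdots+u\,\sigma(u)\cdots\sigma^{\ell-2}(u)\big)\,\in\,L.
$$
As $\ell$ divides $h$, we have $b\in1+h^{2n+1}\ov\Lambda$. As $u$ has norm $1$, we have $u\,\sigma(b)=b$. If $C$ is ramified at an ordering of $L$, then $\ell=2$ and $u=\Nrd_C(a)$ is positive there; so $b=(1+u)/2$ is positive there too. By Lemma~\ref{lem:localnorm}, and Prop.~\ref{prop:hasse} applied over $L$, we get $b\in\Nrd(D_L^*)=\Nrd(C^*)$. Since $\SK(C)=1$ by induction, Lemma~\ref{lem:wang} gives $a\in D'$.
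\end{proof}

\section{Some consequences of the triviality of $\operatorname{SK}_1$}\label{sec:consequences}

In this section division algebras may have any finite degree, and $\mu_F$ is the group of roots of unity in a field $F$.

\begin{corollary}\label{cor:suslin}
Let $D$ be a division algebra with center $F$, whose degree is invertible in $F$.
\begin{enumerate}[font=\normalfont]
\item[(i)] If $F$ has Kronecker dimension at most $2$, then the reduced norm gives isomorphisms
$$
K_1(D)\,\cong\,\Nrd(D^*)\qquad\text{and}\qquad\TK(D)\,\cong\,\mu_F\cap\Nrd(D^*).
$$
If $F$ is also finitely generated, then $\TK(D)$ is a finite cyclic group.
\item[(ii)] If $F$ is finitely generated and $\cd_\ell(F)\le3$ for the primes $\ell$ dividing $\deg(D)$, then $\SK(D)=1$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i), the algebra $D$ and any element of $D^{(1)}$ are defined over a finitely generated subfield of $F$. That subfield is finite, global, or two-dimensional global. So $\SK(D)=1$ by Wang's theorem and Th.~\ref{thm:main}, and (i) follows. A finitely generated field of Kronecker dimension $d$ has $\cd_\ell\ge d+1$ for $\ell\ne\charr(F)$. So (ii) follows from (i).
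\end{proof}

\begin{remark}
Let $E$ be a graded division algebra with center $T$. Suppose that $T_0$ has Kronecker dimension at most $2$ and that the degree of $E_0$ is invertible in $T_0$. Then the term $\SK(E_0)$ in the diagram of \cite[Th.~3.2]{KKW} vanishes. In the notation of that paper, its two rows combine to give the exact sequence
$$
\Gamma_E/\Gamma_T\wedge\Gamma_E/\Gamma_T\,\longrightarrow\,\mathcal H_\mu\big(G,\Nrd_{E_0}(E_0^*)\big)\,\longrightarrow\,\TK(E)\,\longrightarrow\,1.
$$
This is obtained in \cite[Th.~3.6(iii)]{KKW} when $E$ is semiramified.
\end{remark}

We close by showing that the bound on the dimension is exact. The examples are Platonov's \cite{P}, placed over an arbitrary finitely generated field.

\begin{theorem}\label{thm:sharp}
For a finitely generated field $F$, the following are equivalent:
\begin{enumerate}[font=\normalfont]
\item[(i)] $\SK(A)=1$ for every central simple $F$-algebra $A$ of degree invertible in $F$.
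\item[(ii)] $F$ has Kronecker dimension at most $2$.
\end{enumerate}
In particular, if $\charr(F)=0$, then the Tannaka--Artin problem for $F$ has a positive answer if and only if $F$ has transcendence degree at most $1$ over $\qq$.
\end{theorem}

\begin{proof}
By Cor.~\ref{cor:suslin}, (ii) implies (i). Suppose (ii) fails. Then $F$ is the function field of a smooth variety of dimension $d\ge2$ over a global field $k$. Choose a closed point with residue field $k_1$ separable over $k$, and regular parameters $x_1,\dots,x_d$ there. Fix a prime $\ell\ne\charr(F)$. Choose distinct finite places $v,v'$ of $k$ which split completely in $k_1(\mu_\ell)$. Then
$$
F\,\subseteq\,\Omega\,=\,\Omega_0((x_{d-1}))((x_d)),\qquad\text{where}\quad\Omega_0=k_v((x_1))\cdots((x_{d-2})).
$$
By the Grunwald--Wang theorem, there are cyclic extensions $L_1,L_2$ of $k$ of degree $\ell$ whose compositum $L$ has local degree $\ell^2$ at $v$ and at $v'$. Let $G=\opn{Gal}(L/k)$. By class field theory, $\widehat H^{-1}(G,L_v^*)$ and $\widehat H^{-1}(G,L_{v'}^*)$ have order $\ell$, and each maps isomorphically to $\widehat H^{-1}$ of the id\`ele class group of $L$. So some $c\in L^*$ with $N_{L/k}(c)=1$ is nontrivial in $\widehat H^{-1}(G,L_v^*)$.

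Let $A=(L_1F/F,x_{d-1})\otimes_F(L_2F/F,x_d)$, a tensor product of cyclic algebras. Then $c\in A^{(1)}$. By Platonov's formula (see \cite[Cor.~4.10(iv)]{HW}), $\SK(A_\Omega)\cong\widehat H^{-1}(G,(L\Omega_0)^*)$, and the class of $c$ corresponds to the class of $c$. Taking leading coefficients gives a $G$-equivariant retraction $(L\Omega_0)^*\to L_v^*$. So this class is nontrivial, and $\SK(A)\ne1$.
\end{proof}

\begin{thebibliography}{999999}

\bibitem[Ab]{Ab} S.~Abhyankar, On the valuations centered in a local domain, Amer.~J.~Math., \textbf{78} (1956), 321--348.

\bibitem[Ar]{Ar} J.~K.~Arason, Primideale im graduierten Wittring und im mod $2$ Cohomologiering, Math.~Z., \textbf{145} (1975), 139--143.

\bibitem[B]{B} N.~Bhaskhar, Reduced Whitehead groups of prime exponent algebras over $p$-adic curves, Doc.~Math., \textbf{26} (2021), 337--413.

\bibitem[BK]{BK} S.~Bloch and K.~Kato, $p$-adic \'etale cohomology, Publ.~Math.~IH\'ES, \textbf{63} (1986), 107--152.

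\bibitem[CM]{CM} D.~Clausen and A.~Mathew, Hyperdescent and \'etale $K$-theory, Invent.~Math., \textbf{225} (2021), 981--1076.

\bibitem[GH1]{GH1} T.~Geisser and L.~Hesselholt, Topological cyclic homology of schemes, Proc.~Sympos.~Pure Math., \textbf{67} (1999), 41--87.

\bibitem[GH2]{GH2} T.~Geisser and L.~Hesselholt, On the relative and bi-relative algebraic $K$-theory of rings of finite characteristic, J.~Amer.~Math.~Soc., \textbf{24} (2011), 29--49.

\bibitem[GL]{GL} T.~Geisser and M.~Levine, The $K$-theory of fields in characteristic $p$, Invent.~Math., \textbf{139} (2000), 459--493.

\bibitem[HW]{HW} R.~Hazrat and A.~R.~Wadsworth, $\mathrm{SK}_1$ of graded division algebras, Israel J.~Math., \textbf{183} (2011), 117--163.

\bibitem[HLL]{HLL} L.~Hesselholt, M.~Larsen, and A.~Lindenstrauss, On the $K$-theory of division algebras over local fields, Invent.~Math., \textbf{219} (2020), 281--329.

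\bibitem[HT]{HT} Y.~Hu and Y.~Tian, Trivialit\'e des groupes de Whitehead r\'eduits avec applications \`a l'approximation faible et l'approximation forte, arXiv:2401.05017.

\bibitem[K1]{K1} K.~Kato, A generalization of local class field theory by using $K$-groups, I, J.~Fac.~Sci.~Univ.~Tokyo Sect.~IA Math., \textbf{26} (1979), 303--376.

\bibitem[K2]{K2} K.~Kato, A Hasse principle for two dimensional global fields, J.~Reine Angew.~Math., \textbf{366} (1986), 142--183.

\bibitem[KS]{KS} K.~Kato and S.~Saito, Global class field theory of arithmetic schemes, Contemp.~Math., \textbf{55} (1986), 255--331.

\bibitem[KST]{KST} M.~Kerz, F.~Strunk, and G.~Tamme, Algebraic $K$-theory and descent for blow-ups, Invent.~Math., \textbf{211} (2018), 523--577.

\bibitem[KKW]{KKW} H.~V.~Khanh, N.~D.~A.~Khoa, and A.~R.~Wadsworth, The group $\mathrm{TK}_1$ of graded and valued division algebras, arXiv:2607.17231.

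\bibitem[LT]{LT} M.~Land and G.~Tamme, On the $K$-theory of pullbacks, Ann.~of Math., \textbf{190} (2019), 877--930.

\bibitem[Li]{Li} J.~Lipman, Desingularization of two-dimensional schemes, Ann.~of Math., \textbf{107} (1978), 151--207.

\bibitem[Ma]{Ma} H.~Matsukawa, Twisted $K$-theory and reduced norms over global and higher local fields, arXiv:2611.29825.

\bibitem[Mc]{Mc} R.~McCarthy, Relative algebraic $K$-theory and topological cyclic homology, Acta Math., \textbf{179} (1997), 197--222.

\bibitem[Me]{Me} A.~S.~Merkurjev, Invariants of algebraic groups, J.~Reine Angew.~Math., \textbf{508} (1999), 127--156.

\bibitem[MS]{MS} A.~S.~Merkurjev and A.~A.~Suslin, $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism, Math.~USSR Izv., \textbf{21} (1983), 307--340.

\bibitem[OVV]{OVV} D.~Orlov, A.~Vishik, and V.~Voevodsky, An exact sequence for $K^M_*/2$ with applications to quadratic forms, Ann.~of Math., \textbf{165} (2007), 1--13.

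\bibitem[PPS]{PPS} R.~Parimala, R.~Preeti, and V.~Suresh, Local-global principle for reduced norms over function fields of $p$-adic curves, Compos.~Math., \textbf{154} (2018), 410--458.

\bibitem[P]{P} V.~P.~Platonov, The Tannaka--Artin problem and reduced $K$-theory, Math.~USSR Izv., \textbf{10} (1976), 211--243.

\bibitem[So]{So} A.~Soman, On triviality of reduced Whitehead group over Henselian fields, arXiv:1609.01403.

\bibitem[S1]{S1} A.~A.~Suslin, Algebraic $K$-theory and the norm-residue homomorphism, J.~Soviet Math., \textbf{30} (1985), 2556--2611.

\bibitem[S2]{S2} A.~A.~Suslin, $\mathrm{SK}_1$ of division algebras and Galois cohomology, Adv.~Soviet Math., \textbf{4} (1991), 75--99.

\bibitem[T]{T} R.~W.~Thomason, Les $K$-groupes d'un sch\'ema \'eclat\'e et une formule d'intersection exc\'edentaire, Invent.~Math., \textbf{112} (1993), 195--215.

\bibitem[TT]{TT} R.~W.~Thomason and T.~Trobaugh, Higher algebraic $K$-theory of schemes and of derived categories, pp.~247--435 in \emph{The Grothendieck Festschrift}, Vol.~III, Birkh\"auser, Boston, 1990.

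\bibitem[TW]{TW} J.-P.~Tignol and A.~R.~Wadsworth, \emph{Value Functions on Simple Algebras, and Associated Graded Rings}, Springer, Cham, 2015.

\bibitem[V]{V} V.~Voevodsky, On motivic cohomology with $\mathbb Z/l$-coefficients, Ann.~of Math., \textbf{174} (2011), 401--438.

\bibitem[W]{W} S.~Wang, On the commutator group of a simple algebra, Amer.~J.~Math., \textbf{72} (1950), 323--334.

\bibitem[Y]{Y} V.~I.~Yanchevski\u{\i}, Commutator subgroups of simple algebras with surjective reduced norms, Dokl.~Akad.~Nauk SSSR, \textbf{221} (1975), 1056--1058 (in Russian).

\end{thebibliography}
\end{document}
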